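# Global stability of strong rarefaction waves for the one-dimensional Navier–Stokes–Fourier system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a viscous, heat-conducting ideal polytropic gas with constant transport coefficients in one space dimension. We prove that rarefaction waves of any strength are asymptotically stable under arbitrarily large $H^1$ perturbations, for every adiabatic exponent $\gamma>1$. The same holds on the half-line with an impermeable wall, and for the outflow problem under an explicit condition that does not involve the initial data. If the Riemann solution also contains a contact discontinuity, of any strength, we prove convergence in relative entropy in the self-similar scaling, at the optimal rate. The main tool is a scale-invariant bound on the entropy flux through cold gas, obtained from a two-point interaction functional.

## 1. Introduction

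In mass coordinates, the specific volume $v>0$, velocity $u$ and temperature $\theta>0$ of the gas satisfy

$$
v_t=u_x,\qquad u_t=\sigma_x,\qquad c_v\theta_t=\sigma u_x+q_x,\qquad 
\sigma=\frac{\mu u_x-R\theta}{v},\quad q=\frac{\kappa\theta_x}{v}. \tag{1.1}
$$

Here $\mu,\kappa,R>0$ and $\gamma>1$ are arbitrary constants, and $c_v=R/(\gamma-1)$. After rescaling $\theta$ and $(t,x)$ we may assume $R=\mu=1$. The pressure is then $p=\theta/v$. We write $z=(v,u,\theta)$.

The large-time behaviour of (1.1) is expected to be governed by the Riemann problem for the Euler equations. For the isentropic model, Matsumura and Nishihara [MN1, MN2] proved that rarefaction waves are stable with no smallness of either the wave or the perturbation. This paper proves the corresponding theorem for the full system.

### Known results

For (1.1), constant states are stable under large perturbations by the work of Kazhikhov–Shelukhin [KS], Jiang [J] and Li–Liang [LL]. For nontrivial waves, the previous results known to us all need a small parameter.

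* **Small perturbation.** Kawashima–Matsumura–Nishihara [KMN] and Liu–Xin [LX] treated weak rarefaction waves. Nishihara–Yang–Zhao [NYZ] treated strong ones.
* **Small $\gamma-1$.** Large perturbations are allowed in [NYZ] when $\gamma$ is close to $1$; see also [DLZ].
* **Small wave, with a threshold depending on the perturbation.** Wan–Wang–Zou [WWZ1] treated stationary solutions of the outflow problem for all $\gamma$, and raised the question for rarefaction waves. Wan–Wang–Zhao [WWZ2] treated weak rarefaction waves on the half-line. Huang–Wang [HW] treated weak rarefaction and contact waves on the line. Recent work [PSW, WZ, LiL] weakens the dependence of the threshold on the data, allows variable coefficients, or gives decay rates for contact waves. The threshold still depends on the data.

These results do not show that any fixed nontrivial rarefaction wave of a fixed gas attracts all data.

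### New results

Let $z^R(x/t)$ be a *shock-free* Riemann solution of the Euler equations. It consists of four states $z_-,z_l,z_r,z_+\in(0,\infty)\times\mathbb R\times(0,\infty)$, joined in this order by a 1-rarefaction, a contact discontinuity ($u_l=u_r$, $p_l=p_r$) and a 3-rarefaction. Each wave may be trivial or arbitrarily strong. On the line we consider all data with

$$
\inf v_0>0,\qquad \inf\theta_0>0,\qquad z_0'\in L^2(\mathbb R),\qquad z_0-z_\pm\in L^2(\mathbb R_\pm). \tag{1.2}
$$

**Theorem 1.** *Assume $z_l=z_r$. For every $z_0$ satisfying (1.2), system (1.1) has a unique global strong solution. There is a constant $C$ such that $C^{-1}\le v,\theta\le C$ on $[0,\infty)\times\mathbb R$, and*

$$
\lim_{t\to\infty}\ \sup_{x\in\mathbb R}|z(t,x)-z^R(x/t)|=0 .
$$

With $c_\pm=\sqrt{\gamma\theta_\pm}$, the hypothesis says that $\theta_-v_-^{\gamma-1}=\theta_+v_+^{\gamma-1}$ and

$$
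|c_+-c_-|\le\tfrac{\gamma-1}{2}(u_+-u_-)<c_++c_- .
$$

This is the whole range of Riemann solutions made of rarefaction waves without vacuum.

For the other two theorems, let $\Phi(s)=s-1-\log s$ and define the relative entropy

$$
\eta(z|\bar z)=\tfrac12(u-U)^2+\Theta\,\Phi(v/V)+c_v\Theta\,\Phi(\theta/\Theta),\qquad \bar z=(V,U,\Theta).
$$

In the setting of [WWZ1, WWZ2], the gas occupies the Eulerian half-line $y>0$, and $(u,\theta)=(u_-,\theta_-)$ at $y=0$, with $u_-\le0$. Suppose $z_-=(v_-,u_-,\theta_-)$ is joined to $z_+$ by a 3-rarefaction, and let $z^E(y/t)$ be this wave in Eulerian coordinates.

**Theorem 2.** *Let $M=|u_-|/c_-$ and $a=\eta(z_+|z_-)/\theta_-$. Assume*

$$
M<\frac{a}{e^a-1}, \tag{1.3}
$$

*where the right side means $1$ if $a=0$. Let $z_0-z_+\in H^1(\mathbb R_+)$, with $\inf v_0>0$, $\inf\theta_0>0$ and $(u_0,\theta_0)(0)=(u_-,\theta_-)$. Then the half-line problem has a unique global strong solution. It satisfies $C^{-1}\le v,\theta\le C$ for all time, and $\sup_{y>0}|z(t,y)-z^E(y/t)|\to0$ as $t\to\infty$.*

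For an impermeable wall ($M=0$), condition (1.3) always holds. For subsonic outflow it gives a threshold independent of the data, and this threshold tends to infinity as $M\to0$.

**Theorem 3.** *For every shock-free $z^R$ and every $z_0$ satisfying (1.2), system (1.1) has a unique global strong solution, and*

$$
\int_{\mathbb R}\eta\big(z(t,x)\,\big|\,z^R(x/t)\big)\,dx\le C\sqrt{1+t}\qquad(t>0). \tag{1.4}
$$

*In particular, $z(t,t\,\cdot)\to z^R$ in $L^1_{\rm loc}(\mathbb R)$.*

The order $\sqrt t$ cannot be improved. Small perturbations of a weak contact wave converge uniformly to a profile of width $\sqrt t$ [HLM], and then the integral in (1.4) is at least a multiple of $\sqrt t$. By scaling, (1.4) is also a vanishing dissipation estimate. For contact discontinuities and entropy waves alone, that limit was studied by relative entropy in [VW, FLV].

We do not prove uniform convergence to a strong viscous contact wave, and we do not claim that (1.3) is necessary.

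### The idea

The relative entropy identity contains the error $\int\Theta_x\,q/\theta$, where $q/\theta$ is the entropy flux. Cauchy's inequality reduces this to $\int\Theta_x^2/v$, which the identity does not control where the gas is cold and dense. Earlier work uses a pointwise bound here and pays for it with a small parameter.

We show instead that the entropy flux through the cold region is controlled by the mass of that region and the dissipation inside it (Lemma 4). We then compare $z$ with a wave smoothed on a large scale $L$. This gives $|\Theta_x|\lesssim 1/L$ at the cost of a relative entropy of order $L$. The set $\{\theta<\delta\}$ then has mass $O(L/|\log\delta|)$, and this logarithmic gain closes the estimate.

### Conventions

As in [WWZ1], we write the half-line problem in the mass coordinate $x=Y(t)+\int_0^y v^{-1}\,dy'$. It becomes (1.1) on $\Omega(t)=(Y(t),\infty)$, with

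$$
Y(0)=0,\qquad Y'(t)=|u_-|/v(t,Y(t)),\qquad (u,\theta)(t,Y(t))=(u_-,\theta_-).
$$

On the line, $\Omega(t)=\mathbb R$. Spatial integrals and norms are over $\Omega(t)$, and $\|\cdot\|$ is the $L^2$ norm.

A *strong solution* on $[0,T)$ satisfies $z-z_0\in C([0,T);H^1)$ and $(u_x,\theta_x)\in L^2_{\rm loc}([0,T);H^1)$, with $v,\theta$ bounded away from zero on compact time intervals. On the half-line these conditions refer to the Eulerian variable.

We use the standard local theory (see [WWZ1, Proposition 2.1], [WWZ2], [HW]). A unique strong solution exists for a short time. It continues past any finite $T$ up to which $\|z-z_0\|_{H^1}$, $\|1/v\|_\infty$ and $\|1/\theta\|_\infty$ stay bounded. The energy identities below hold in this class by the usual regularization.

## 2. The entropy flux through cold gas

Put

$$
\mathcal D=\frac{u_x^2}{v\theta}+\frac{\theta_x^2}{v\theta^2},\qquad J=\frac{\theta_x}{v\theta}.
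$$

**Lemma 4.** *Let $z$ be a strong solution on $[0,T]$, on the line or the half-line. Let $0<\delta<\inf\theta_0$ and $m=\sup_{t\le T}|\{x:\theta(t,x)<\delta\}|$. Then*

$$
\int_0^T\!\!\int_{\{\theta\le\delta/2\}}|J|\le C\,m\Big(m+\int_0^T\!\!\int_{\{\theta<\delta\}}\mathcal D\Big), \tag{2.1}
$$

*where $C$ depends only on $\gamma$ and $\kappa$.*

*Proof.* The map $z\mapsto(\delta^{-1}v,\delta^{-1/2}u,\delta^{-1}\theta)(t,\delta^{-1/2}x)$ preserves (1.1) and multiplies both sides of (2.1) by $\delta$. So we may take $\delta=1$. The far-field and boundary temperatures then exceed $1$. Hence the set $\{\theta<1\}$ is bounded and stays away from the boundary.

**The kernel.** Let $\chi(\theta)=(1-\theta)_+$ and, for $\theta<1$, let $A(\theta)=\theta/(1-\theta)$. Then $1+A=1/\chi$, $A'=(1+A)^2$ and $A''=2(1+A)^3$. For $w\in\mathbb R$ and $0<\theta_1,\theta_2<1$, set

$$
H(w,\theta_1,\theta_2)=\frac{w}{2r(1+r)^4},\qquad r=\frac{A(\theta_1)+A(\theta_2)+w^2}{2}.
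$$

Set $H=0$ if $\theta_1\ge1$ or $\theta_2\ge1$.

We have $|w|\le\sqrt{2r}$, $A'(\theta_k)\le C(1+r)^2$ and $A''(\theta_k)\le C(1+r)^4/r$. Therefore a derivative of $H$ of order $i$ in $w$ and total order $j$ in $(\theta_1,\theta_2)$, with $i+j\le2$, satisfies

$$
|\partial_w^i\partial_\theta^jH|\le C\,r^{-\frac{1+i}2-j}(1+r)^{2j-4}\le C\,\chi(\theta_k)^{5/2}\,\theta_k^{-\frac{1+i}2-j}\qquad(k=1,2). \tag{2.2}
$$

The second inequality uses $r\ge A(\theta_k)/2$, which gives $\chi$ the exponent $\frac{9+i}2-j\ge\frac52$. In particular $H$ is $C^2$ on $\mathbb R\times(0,\infty)^2$. On the diagonal,

$$
2H_w(0,\theta,\theta)=\chi^5/\theta,\qquad H_{\theta_k}(0,\theta,\theta)=0. \tag{2.3}
$$

**The interaction functional.** Let a subscript $k$ denote evaluation at $x_k$, and define

$$
Q(t)=\iint_{x_1<x_2}H(u_2-u_1,\theta_1,\theta_2)\,dx_1dx_2,\qquad 
n=\chi^5\Big(\frac{v\sigma^2}{\theta^2}+\frac{\theta_x^2}{v\theta^3}\Big).
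$$

By (1.1),

$$
Q'=\iint_{x_1<x_2}\sum_{k=1}^2\Big[(-1)^kH_w\,(\sigma_x)_k+c_v^{-1}H_{\theta_k}(\sigma u_x+q_x)_k\Big].
$$

Integrate the terms containing $\sigma_x$ and $q_x$ by parts. By (2.3),

$$
Q'=-\int\frac{\chi^5}{\theta}\,\sigma+\mathcal N,
$$

where

$$
\mathcal N=\iint_{x_1<x_2}\sum_{k=1}^2\Big[-(-1)^k\sigma_k\,\partial_{x_k}H_w+c_v^{-1}\big(H_{\theta_k}(\sigma u_x)_k-q_k\,\partial_{x_k}H_{\theta_k}\big)\Big].
$$

In the $k$-th summand, apply (2.2) with that $k$. The other variable ranges over a set of measure at most $m$. Hence

$$
|\mathcal N|\le Cm\int\chi^{5/2}\Big[|\sigma|\Big(\frac{|u_x|}{\theta^{3/2}}+\frac{|\theta_x|}{\theta^2}\Big)+\frac{|\theta_x|}{v}\Big(\frac{|u_x|}{\theta^2}+\frac{|\theta_x|}{\theta^{5/2}}\Big)\Big].
$$

The bracket factors as

$$
\Big(\frac{\sqrt v\,|\sigma|}{\theta}+\frac{|\theta_x|}{\sqrt v\,\theta^{3/2}}\Big)\Big(\frac{|u_x|}{\sqrt{v\theta}}+\frac{|\theta_x|}{\sqrt v\,\theta}\Big),
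$$

so $|\mathcal N|\le Cm\int\sqrt{n\mathcal D}$.

**Completing a square.** Let $g=\chi^5/\theta^2$ and $G(\theta)=\int_\theta^\infty g$. The temperature equation gives

$$
\frac{d}{dt}\int c_vG(\theta)=-\int g\,\sigma u_x+\kappa\int g'\,\frac{\theta_x^2}{v}.
$$

Put $F=\int c_vG(\theta)-Q$. Since $u_x-\theta=v\sigma$ and $-g'\ge2\chi^5/\theta^3$,

$$
F'=-\int g\,v\sigma^2+\kappa\int g'\,\frac{\theta_x^2}{v}-\mathcal N\le-\frac1C\int n+Cm^2\int_{\{\theta<1\}}\mathcal D .
$$

We have $F(0)=0$. From $-(\chi^6/\theta)'\le6g$ we get $G\ge\chi^6/(6\theta)$. The first bound in (2.2) then gives $|H|\le C\chi(\theta_1)^{9/2}\theta_1^{-1/2}\le C\sqrt{G(\theta_1)}$. Thus $|Q|\le Cm^{3/2}(\int G)^{1/2}$, and so $F\ge-Cm^3$. It follows that

$$
\int_0^T\!\!\int n\le Cm^2\Big(m+\int_0^T\!\!\int_{\{\theta<1\}}\mathcal D\Big). \tag{2.4}
$$

Finally, $\theta=u_x-v\sigma$ gives

$$
J=\frac{\theta_xu_x}{v\theta^2}-\frac{\sigma\theta_x}{\theta^2}.
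$$

Hence $|J|\le C\sqrt{n\mathcal D}$ where $\theta\le\frac12$. Now (2.1) follows from (2.4) and the Cauchy–Schwarz inequality. ∎

## 3. The relative entropy estimate

We treat the three theorems together. Put $\iota=0$ if $z_l=z_r$ and $\iota=1$ otherwise. On the half-line we take $z_-=z_l=z_r$, so $\iota=0$. In this section, $C$ and $c_1$ depend only on $\gamma$, $\kappa$ and $z^R$.

### 3.1 A smooth Euler solution

We use the Burgers smoothing of [MN1], with compactly supported derivatives so that the waves do not interact. Fix a smooth nondecreasing function $S$ with $S=0$ on $(-\infty,0]$, $S=1$ on $[1,\infty)$, and $S'$ unimodal.

Let $[w_-,w_+]\subset(0,\infty)$ be the interval of speeds of the 3-rarefaction. Let $w$ solve

$$
w_t+ww_x=0,\qquad w_0(x)=w_-+(w_+-w_-)S(x-1).
$$

On $x\ge1$ set $\bar z_1=z^R(w(t,x))$. Define $\bar z_1$ on $x\le-1$ in the same way from the 1-rarefaction, whose speeds are negative, using $S(x+2)$. A trivial wave is represented by its constant state. On $|x|\le1$ set

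$$
U=u_l,\qquad \Theta=\theta_l+(\theta_r-\theta_l)S\big(\tfrac{x+1}2\big),\qquad V=\Theta/p_l .
$$

For $L\ge1$ let

$$
\bar z(t,x)=(V,U,\Theta)(t,x)=\bar z_1(t/L,\;x/L-N),\qquad P=\Theta/V .
$$

Here $N=0$ on the line. On the half-line, $N$ is chosen in §3.4. The function $\bar z$ is smooth, takes values in a fixed compact set of states, and solves

$$
V_t=U_x,\qquad U_t=-P_x,\qquad c_v\Theta_t=-PU_x .
$$

Along characteristics, $w_x=w_0'/(1+tw_0')$ and $w_{xx}=w_0''/(1+tw_0')^3$. Thus $w_x$ is nonnegative and unimodal, and $\|w_{xx}\|_{L^1}=2\|w_x\|_\infty\le C/(1+t)$. Since $w_0'\ge0$ has bounded second derivative, $|w_0''|^2\le Cw_0'$, and therefore $|w_{xx}|\le C(1+t)^{-1/2}$. In each fan, $u^R$ has strictly positive derivative.

With $I=[-L,L]$ and $\varepsilon(t)=(L+t)^{-1}+\iota L^{-1}$, we obtain

$$
\begin{gathered}
U_x\ge0,\qquad |\bar z_x|^2\le CL^{-1}U_x+C\iota L^{-2}\mathbf 1_I,\\
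\|\bar z_x\|_\infty+\|\bar z_x\|^2+\|\bar z_{xx}\|_{L^1}\le C\varepsilon(t),\\
\varrho(t):=\|\bar z_x\|_\infty^2+\|\bar z_{xx}\|^2\le C(1+t)^{-3/2}+C\iota .
\end{gathered} \tag{3.1}
$$

Each state in a fan has the same speed in $\bar z$ as in $z^R$, and is displaced by at most $(N+2)L$. Hence

$$
\begin{aligned}
\|\bar z(t)-z^R(\cdot/t)\|^2&\le C(N+2)L,\\
\|\bar z(t)-z^R(\cdot/t)\|_\infty&\le C(N+2)L/t\qquad\text{if }\iota=0 .
\end{aligned} \tag{3.2}
$$

### 3.2 A pointwise inequality

Write

$$
(\phi,\psi,\zeta)=z-\bar z,\qquad \ell=\log(\theta/\Theta),\qquad \eta=\eta(z|\bar z),\qquad \Pi=\Phi(p/P).
$$

The classical relative entropy identity (cf. [KMN, NYZ]) reads

$$
\eta_t+PU_x\big[\Pi+\gamma\Phi(v/V)\big]+\mathcal T=\Big[\psi(\sigma+P)+\frac{\zeta}{\theta}\,q\Big]_x, \tag{3.3}
$$

where

$$
\mathcal T=\Theta\Big(\frac{u_x^2}{v\theta}+\frac{\kappa\theta_x^2}{v\theta^2}\Big)-\frac{U_xu_x}{v}-\kappa\Theta_xJ .
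$$

To check it, let $s=c_v\log\theta+\log v$, define $\bar s$ likewise, and differentiate

$$
\eta=\tfrac12\psi^2+c_v\zeta+P\phi-\Theta(s-\bar s).
$$

Use $s_t=u_x^2/(v\theta)+q_x/\theta$, $\bar s_t=0$, $P_t=-\gamma PU_x/V$, and $s-\bar s=c_v[\log(p/P)+\gamma\log(v/V)]$.

Let $\xi=(\psi,\ell)$ and $\mathcal R=\{|\psi|\le1,\ |\ell|\le1\}$. The following bounds are elementary:

$$
\begin{gathered}
v+\theta+u^2+|\log v|+|\log\theta|\le C(1+\eta),\\
|\xi|^2\le C\eta\ \text{ on }\mathcal R,\qquad 1\le C\eta\ \text{ off }\mathcal R .
\end{gathered} \tag{3.4}
$$

Define

$$
\mathcal D_*=\begin{cases}|\xi_x|^2/v&\text{on }\mathcal R,\\ \mathcal D&\text{off }\mathcal R,\end{cases}\qquad D(t)=\int\mathcal D_*,\qquad E(t)=\int\eta .
$$

Fix $\varphi\in C_c^\infty((-1,1)^2)$ with $\varphi(0)=1$. Put $\hat\xi=\varphi(\xi)\xi$ and $W=(U_x,\kappa\Theta_x)$.

**Lemma 5.** *There is $c_1>0$ such that, for every $\delta\in(0,1)$,*

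$$
\mathcal T\ge c_1\mathcal D_*+\frac{W\cdot\hat\xi_x}{V}-C|\bar z_x|^2\Big(|\hat\xi|+\frac{\eta+\Pi}{\delta}\Big)-C|\bar z_x|\,|J|\,\mathbf 1_{\{\theta\le\delta/2\}} .
$$

*Proof.* Off $\mathcal R$ we have $\hat\xi_x=0$ and $p\le C(1+\Pi)\le C(\eta+\Pi)$. Also $|u_x|/v\le\sqrt{p\mathcal D}$, and

$$
|J|\le\sqrt{\mathcal D/v}\le\sqrt{2p\mathcal D/\delta}\qquad\text{where }\theta>\delta/2 .
$$

Cauchy's inequality gives the claim off $\mathcal R$.

On $\mathcal R$ we expand:

$$
v\mathcal T=e^{-\ell}\psi_x^2+\kappa\Theta\ell_x^2+(2e^{-\ell}-1)U_x\psi_x+\kappa\Theta_x\ell_x+(e^{-\ell}-1)U_x^2 .
$$

Since $|\hat\xi_x-\xi_x|\le C|\xi||\xi_x|$ and $\frac1v-\frac1V=-\frac{\phi}{vV}$, Cauchy's inequality gives

$$
\mathcal T-\frac{W\cdot\hat\xi_x}{V}\ge c_1\frac{|\xi_x|^2}{v}-C|\bar z_x|^2\,\frac{|\xi|+\phi^2}{v}.
$$

If $v\ge V/(2e)$, the last fraction is at most $C(|\hat\xi|+\eta)$, because $|\xi|\le|\hat\xi|+C|\xi|^2$. If $v<V/(2e)$, then $p/P\ge2$, and the fraction is at most $C/v\le C\Pi$. ∎

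By (3.4), $v|\hat\xi|^2\le C\eta$. Consequently

$$
\|\hat\xi\|_\infty^2\le2\int|\hat\xi||\hat\xi_x|\le C\sqrt{ED}. \tag{3.5}
$$

### 3.3 The pressure in the contact layer

The next lemma is needed only for Theorem 3. It is a one-dimensional pressure estimate of Bogovskii type.

**Lemma 6.** *On the line, if $E\le KL$ on $[0,t]$, then $\int_0^t\int_I\Pi\le C_KL(L+t)$.*

*Proof.* Fix a smooth $\omega_1\ge0$ supported in $[-2,2]$, with integral $1$ and $\omega_1\ge\frac14$ on $[-1,1]$. Let $\omega(x)=L^{-1}\omega_1(x/L)$ and $\langle v\rangle=\int\omega v$.

By (3.4), the functions $v,\theta,u^2,|\log v|$ have integrals at most $C_KL$ over $[-2L,2L]$. Jensen's inequality gives $\langle v\rangle\ge\exp\int\omega\log v\ge1/C_K$. The function

$$
\beta(t,x)=\int_{-\infty}^x\omega\,\big(1-v/\langle v\rangle\big)
$$

is supported in $[-2L,2L]$ and satisfies $|\beta|\le1$. Using $v_t=u_x$ and integrating by parts, we get

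$$
|\beta_t|\le C_K\Big(\omega|u|+\int|\omega'||u|\Big)\le C_K\,\frac{1+|u|}{L}.
$$

Test $u_t=\sigma_x$ with $\beta$, and use $\sigma=(\log v)_t-p$ and $v\sigma=u_x-\theta$. This gives

$$
\int\omega p=\frac d{dt}\int(\beta u+\omega\log v)-\int\beta_tu+\frac1{\langle v\rangle}\int(\omega'u+\omega\theta).
$$

The differentiated integral is bounded by $C_KL$, and the last two terms by $C_K$. So $\int_0^t\int\omega p\le C_K(L+t)$. The lemma follows since $\Pi\le C(1+p+\eta)$. ∎

### 3.4 Closing the estimate

**Proposition 7.** *In the setting of any of Theorems 1–3, there are constants $K,L_0,\tau>0$, and a choice of $N$ on the half-line, with the following property. Let $L\ge L_0$, and let $z$ be a strong solution on $[0,T)$, where $T\le\tau L^2$ if $\iota=1$. Then*

$$
E(t)+\frac{c_1}4\int_0^tD\le KL\qquad(0\le t<T).
$$

*On the half-line, moreover, $\bar z=z_-$ near $x=Y(t)$ for all $t<T$.*

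*Proof.* **Initial entropy.** On the line, (1.2) gives $E(0)\le K_0L$ with $K_0$ independent of $L$.

On the half-line let $\lambda=c_-/v_-$, so that $\bar z=z_-$ for $x\le\lambda t+(N+1)L$. Since $z_0-z_+\in L^2$, for each fixed $N$ and all large $L$ we have

$$
E(0)\le K_0L,\qquad K_0=a\theta_-N+C .
$$

By (1.3) there is $\alpha>a$ with $M(e^\alpha-1)\le\alpha$. Fix $N$ so large that $K_0+1<\alpha\theta_-N$.

In both cases put $K=K_0+2$. We argue by continuity, on a time interval where

$$
E\le KL\qquad\text{and, on the half-line,}\qquad Y(t)\le\lambda t+NL . \tag{3.6}
$$

**The differential inequality.** Under (3.6), $\psi$, $\zeta$ and $\hat\xi$ vanish at the boundary. Integrating (3.3) in $x$ therefore produces only the boundary term

$$
B=Y'\,\theta_-\,\Phi\big(v(t,Y)/v_-\big)\ge0 .
$$

On the line we set $B=0$.

Apply Lemma 5 and integrate $W\cdot\hat\xi_x/V$ by parts. By (3.1) and (3.5), the two terms containing $\hat\xi$ contribute at most

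$$
C\varepsilon\|\hat\xi\|_\infty\le\tfrac{c_1}2D+C\varepsilon^{4/3}E^{1/3}.
$$

If $\delta L$ is large enough, the error $C(\delta L)^{-1}U_x\Pi$ is absorbed by $PU_x\Pi$. We obtain

$$
E'+B+\frac{c_1}2D\le C\varepsilon^{4/3}E^{1/3}+\frac C\delta\varepsilon^2E+\frac{C\iota}{\delta L^2}\int_I\Pi+\frac CL\int_{\{\theta\le\delta/2\}}|J| . \tag{3.7}
$$

By (3.6) and Lemma 6, the integral over $[0,t]$ of the first three terms on the right is at most $C_{K,\delta}(1+\iota t/L)$.

**Choice of $\delta$, then of $L$.** For small $\delta$, the set $\{\theta<\delta\}$ is disjoint from $\mathcal R$, and $\eta\ge C^{-1}|\log\delta|$ on it. So the number $m$ of Lemma 4 satisfies

$$
m\le CKL/|\log\delta| .
$$

By Lemma 4, the time integral of the last term of (3.7) is at most $C\frac mL\big(m+\int_0^tD\big)$. Fix $\delta<\inf\theta_0$, independent of $L$, so small that this is at most $\frac L2+\frac{c_1}4\int_0^tD$.

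Next choose $L_0$ large and $\tau$ small, so that $C_{K,\delta}(1+\tau L)\le L/2$ for $L\ge L_0$. Then

$$
E(t)+\int_0^tB+\frac{c_1}4\int_0^tD\le(K_0+1)L . \tag{3.8}
$$

This strictly improves the first condition in (3.6).

**The boundary does not reach the wave.** Let $b=v_-/v(t,Y)$. Then

$$
Y'=M\lambda b,\qquad B=M\lambda\theta_-(b\log b-b+1).
$$

Young's inequality $\alpha b\le b\log b-b+e^\alpha$ and the choice of $\alpha$ give $\alpha Y'\le B/\theta_-+\alpha\lambda$. By (3.8),

$$
Y(t)\le\lambda t+\frac{(K_0+1)L}{\alpha\theta_-}<\lambda t+NL .
$$

This strictly improves the second condition in (3.6). Hence (3.6) and (3.8) hold on all of $[0,T)$. ∎

## 4. Pointwise and $H^1$ bounds

From now on $L$ is fixed, and constants may depend on $L$ and the data.

**Proposition 8.** *In the situation of Proposition 7, for $0\le t<T$ we have $C^{-1}\le v\le C$, $\theta\ge C^{-1}(1+t)^{-1}$, and*

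$$
\|(\phi,\psi,\zeta)(t)\|_{H^1}^2+\int_0^t\big(\|\phi_x\|^2+\|(\psi_x,\zeta_x)\|_{H^1}^2\big)\le C,
$$

*with $C$ independent of $t$ and $T$. If $T=\infty$, then $\|(\phi,\psi,\zeta)(t)\|_\infty\to0$.*

*Proof.* We know that $E$ is bounded and that $D,\varrho\in L^1(0,T)$. On the half-line, $\psi=\zeta=0$ at the boundary. Put $\theta_*=e^{-1}\inf\Theta$ and $\theta^*=e\sup\Theta$.

The sets $\{\theta<\theta_*\}$ and $\{\theta>\theta^*\}$ lie off $\mathcal R$. By (3.4), $1+v+\theta$ has bounded integral over them. Integrating $(\log\theta)_x$ over the first set and $(\sqrt\theta)_x$ over the second, and using the Cauchy–Schwarz inequality, we get

$$
\theta\ge\theta_*e^{-C\sqrt D},\qquad\big(\sqrt\theta-\sqrt{\theta^*}\big)_+^2\le CD\,\|v\|_\infty . \tag{4.1}
$$

**Step 1: the specific volume.** We use a local representation formula in the manner of [KS, J]. Fix $t_1<T$ and a unit interval $I'\subset\Omega(t_1)$. Since $Y$ is nondecreasing, $I'\subset\Omega(t)$ for all $t\le t_1$. By Jensen's inequality, $\int_{I'}v$ and $\int_{I'}\theta$ lie between positive constants.

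For $x\in I'$, the momentum equation gives

$$
\sigma=\int_{I'}\sigma+\Psi_t,\qquad \Psi(t,x)=\int_{I'}\int_{x'}^xu(t,x'')\,dx''\,dx',\qquad|\Psi|\le C .
$$

Let $k(t)=\exp(-\int_0^t\int_{I'}\sigma)$. From $v_t=\sigma v+\theta$ we get $(ke^{-\Psi}v)_t=ke^{-\Psi}\theta$. Writing $\asymp$ for two-sided bounds, it follows that

$$
k(t)v(t,x)\asymp1+\int_0^tk(s)\theta(s,x)\,ds . \tag{4.2}
$$

Integrating over $I'$ gives $k\asymp\mathcal K:=1+\int_0^tk$. Thus $(\log\mathcal K)'\asymp1$, and therefore

$$
\frac{k(s)}{k(t)}\ge C^{-1}e^{-C(t-s)},\qquad \frac{k(s)}{k(t)}\le Ce^{-(t-s)/C}\qquad(s\le t).
$$

By (4.1) and (4.2), $\|v(t)\|_\infty\le C+C\int_0^tD\|v\|_\infty$. Gronwall's inequality gives $v\le C$.

For $t\le1$, (4.2) gives $v\ge1/C$ directly. For $t\ge1$, (4.1), (4.2) and Jensen's inequality give

$$
v(t,x)\ge C^{-1}\int_{t-1}^te^{-C\sqrt D}\ge C^{-1}.
$$

So $v\asymp1$. It follows that $\|\phi\|\le C$ and $|p-P|\le C(|\phi|+|\zeta|)$. From (4.1), for some $c_2>0$,

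$$
\theta\le CD\ \text{ on }\{\theta\ge2\theta^*\},\qquad p\ge c_2(1-D)\ \text{ everywhere}. \tag{4.3}
$$

Moreover $c_v\theta_t-q_x=(u_x^2-\theta u_x)/v\ge-C\theta^2$. The comparison principle gives $\theta\ge C^{-1}(1+t)^{-1}$.

**Step 2: $\psi_x\in L^2_{t,x}$.** On $\mathcal R$ use $\zeta_x=\theta\ell_x+\zeta\Theta_x/\Theta$. The complement of $\mathcal R$ has bounded measure. Hence

$$
\int_{\{\theta\le4\theta^*\}}(\psi_x^2+\zeta_x^2)\le C(D+\varrho). \tag{4.4}
$$

Let $j$ be smooth and convex, with $j=0$ on $(0,2\theta^*]$ and $j'=1$ on $[3\theta^*,\infty)$. Multiply the temperature equation by $j'(\theta)$ and use (4.3):

$$
\frac12\int j'\frac{u_x^2}{v}\le\frac d{dt}\int c_vj(\theta)+\frac12\int j'\frac{\theta^2}{v}+\kappa\int j''\frac{\theta_x^2}{v}\le\frac d{dt}\int c_vj(\theta)+CD .
$$

Since $0\le\int j(\theta)\le CE$, this and (4.4) show that

$$
\Lambda:=D+\varrho+\|\psi_x\|^2\in L^1(0,T).
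$$

**Step 3: the $L^2$ estimate for $\zeta$.** This is a variant of the argument of [LL]. Let $\mathcal E=c_v\theta+\frac12\psi^2$. Then

$$
\mathcal E_t=(\sigma\psi+q)_x+\sigma U_x+\psi P_x .
$$

Put $f=(\mathcal E-4c_v\theta^*)_+$ and $\Sigma=\{f>0\}$. The set $\Sigma$ has bounded measure, and $f$ vanishes at the boundary.

On $\Sigma$ we have $\mathcal E\le C\Lambda$. If $c_v\theta\ge\mathcal E/2$, this follows from (4.3). Otherwise $\psi^2>\mathcal E>4c_v\theta^*$, and then $\mathcal E\le C\psi^4\le C\|\psi\|^2\|\psi_x\|^2$.

Multiply the equation for $\mathcal E$ by $f$. On $\Sigma$,

$$
(\sigma\psi+q)\mathcal E_x\ge C^{-1}\theta_x^2-C(\psi^2\psi_x^2+\mathcal E^3),\qquad |\sigma U_x+\psi P_x|\,f\le C(\psi_x^2+\mathcal E^3).
$$

Also $\int_\Sigma\mathcal E^3\le C\Lambda(1+\|f\|^2)$. Therefore

$$
\frac d{dt}\|f\|^2+\frac1C\int_\Sigma\theta_x^2\le C\int\psi^2\psi_x^2+C\Lambda(1+\|f\|^2). \tag{4.5}
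$$

Next multiply $\psi_t=(\sigma+P)_x$ by $\psi^3$. Using $\|\psi\|_\infty^2\le C\|\psi_x\|$ and $\|\zeta\|\le C(1+\|f\|)$, we get

$$
\frac14\frac d{dt}\int\psi^4+3\int\frac{\psi^2\psi_x^2}{v}=3\int\psi^2\psi_x\Big(p-P-\frac{U_x}v\Big)\le C\|\psi_x\|^2(1+\|f\|).
$$

Add a large multiple of this to (4.5) and apply Gronwall's inequality. Since $\{\theta>4\theta^*\}\subset\Sigma$, we conclude with (4.4) that

$$
\|\zeta\|\le C,\qquad \Lambda_1:=\Lambda+\|\zeta_x\|^2\in L^1(0,T).
$$

**Step 4: the volume gradient.** We follow Kanel' [K]. Let $h=\log(v/V)$. Then $h_t=u_x/v-U_x/V$, so $\|h_t\|^2\le C\Lambda_1$. Since $p=Pe^{\ell-h}$,

$$
(p-P)_x=-ph_x+\frac{\zeta_x-\zeta\Theta_x/\Theta}{v}+(p-P)\frac{P_x}{P}. \tag{4.6}
$$

The momentum equation becomes

$$
(h_x-\psi)_t=(p-P)_x-(U_x/V)_x=-ph_x+F_0,\qquad\|F_0\|^2\le C\Lambda_1 . \tag{4.7}
$$

Multiplying by $h_x$ gives

$$
\big(\tfrac12h_x^2-h_x\psi\big)_t+(h_t\psi)_x+ph_x^2=F_0h_x+h_t\psi_x .
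$$

On integration, the moving boundary contributes $-\frac12Y'h_x^2\le0$ to the right side. By (4.3),

$$
\frac d{dt}\int\big(\tfrac12h_x^2-h_x\psi\big)+\frac{c_2}2\|h_x\|^2\le c_2D\|h_x\|^2+C\Lambda_1 .
$$

As $\|\psi\|\le C$, Gronwall's inequality gives

$$
\|h_x\|\le C,\qquad\Lambda_2:=\Lambda_1+\|h_x\|^2\in L^1(0,T).
$$

The bounds for $\phi_x=vh_x+\phi V_x/V$ follow, and $\|v_x\|\le C$.

**Step 5: the gradients of $\psi$ and $\zeta$.** Write

$$
\psi_t=\frac{\psi_{xx}}v+F_1,\qquad c_v\zeta_t=\frac{\kappa\zeta_{xx}}v+F_2,
$$

where

$$
\begin{aligned}
F_1&=\frac{U_{xx}}v-\frac{u_xv_x}{v^2}-(p-P)_x,\\
F_2&=\frac{\kappa\Theta_{xx}}v-\frac{\kappa\theta_xv_x}{v^2}+\frac{u_x^2}v-p\psi_x-(p-P)U_x .
\end{aligned}
$$

On the half-line, $\psi_t=-Y'\psi_x$ at $x=Y(t)$. Hence

$$
\frac12\frac d{dt}\|\psi_x\|^2=-\int\psi_{xx}\psi_t+\frac12Y'\psi_x(t,Y)^2 .
$$

The last term is at most $C\|\psi_x\|\|\psi_{xx}\|$, because $Y'$ is bounded. It is absent on the line. The same statements hold for $\zeta$.

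We have $\|p\|_\infty^2\le C(1+\|\zeta_x\|^2)$. With (4.6) and $\|h_x\|+\|v_x\|\le C$, this gives

$$
\|F_1\|^2\le C\Lambda_2+C\|\psi_x\|\|\psi_{xx}\| .
$$

Therefore

$$
\frac d{dt}\|\psi_x\|^2+\frac1C\|\psi_{xx}\|^2\le C\Lambda_2 . \tag{4.8}
$$

In particular $\|u_x\|\le C$. Then $\|F_2\|^2\le C(\Lambda_2+\|\psi_{xx}\|^2+\|\zeta_x\|\|\zeta_{xx}\|)$, and so

$$
\frac d{dt}\|\zeta_x\|^2+\frac1C\|\zeta_{xx}\|^2\le C(\Lambda_2+\|\psi_{xx}\|^2). \tag{4.9}
$$

Integrating (4.8) and (4.9) completes the $H^1$ estimate.

Finally, let $T=\infty$. Each of $\|h_x\|^2$, $\|\psi_x\|^2$ and $\|\zeta_x\|^2$ is integrable in time. By (4.7)–(4.9) and $\psi_t\in L^2_{t,x}$, each has derivative bounded above by an integrable function. So each tends to zero. Since $\|(h,\psi,\zeta)\|$ is bounded, Sobolev's inequality gives $\|(h,\psi,\zeta)\|_\infty\to0$. ∎

## 5. Proofs of the theorems

**Global existence.** Suppose the maximal existence time $T$ is finite. Choose $L\ge L_0$ with $\tau L^2\ge T$. Proposition 8 bounds $\|z-z_0\|_{H^1}$, $\|1/v\|_\infty$ and $\|1/\theta\|_\infty$ on $[0,T)$. On the half-line these bounds transfer to the Eulerian variable, since $v\asymp1$. This contradicts the continuation criterion, so $T=\infty$ in all three theorems.

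**Proof of Theorem 1.** Here $\iota=0$, so Propositions 7 and 8 apply with $L=L_0$ and $T=\infty$. They give $v\asymp1$, $\theta\le C$ and $\|z-\bar z\|_\infty\to0$. This convergence and the bound $\theta\ge C^{-1}(1+t)^{-1}$ give a uniform positive lower bound for $\theta$. By (3.2), $\|z-z^R(\cdot/t)\|_\infty\to0$. ∎

**Proof of Theorem 2.** The same argument gives the uniform bounds and

$$
\sup_{x\ge Y(t)}|z(t,x)-z^R(x/t)|\to0 .
$$

It remains to change coordinates. Since $\bar z=z_-$ at the boundary, $v(t,Y(t))\to v_-$, and so $Y(t)/t\to M\lambda$.

The Eulerian position of the particle $x$ is $y(t,x)=\int_{Y(t)}^xv$. The Eulerian and Lagrangian waves are related by

$$
z^E(X(s))=z^R(s),\qquad X(s)=\int_{M\lambda}^sv^R .
$$

Hence $|y(t,x)/t-X(x/t)|\le o(1)(1+x/t)$ as $t\to\infty$, uniformly in $x\ge Y(t)$. The function $z^E$ is Lipschitz and is constant for large arguments. Both $y/t$ and $X(x/t)$ are large when $x/t$ is large. Therefore $z^E(y/t)-z^R(x/t)\to0$ uniformly. ∎

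**Proof of Theorem 3.** For $\bar z$ and $z^R$ in a compact set of states, and any state $z$,

$$
\eta(z|z^R)\le C\big(\eta(z|\bar z)+|\bar z-z^R|^2\big).
$$

Indeed, both relative entropies are comparable to squared distances for $z$ in a larger compact set, and they are comparable to each other outside it.

Given $t$, take $L=\max\{L_0,\sqrt{(1+t)/\tau}\}$. Proposition 7 and (3.2) give

$$
\int\eta(z|z^R)\,dx\le C(K+1)L\le C\sqrt{1+t}.
$$

The convergence in $L^1_{\rm loc}$ follows from $|z-z^R|\le C\big(\eta(z|z^R)+\eta(z|z^R)^{1/2}\big)$. ∎
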